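\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\DD{\mathbb{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sG{\mathscr{G}}
\newcommand\sH{\mathscr{H}}
\newcommand\sK{\mathscr{K}}
\newcommand\sN{\mathscr{N}}
\newcommand\step[2]{\smallskip\noindent\textbf{Step #1} (#2).}

\begin{document}

\title[Harmonic maps into trees and the thin obstacle problem]
{Uniqueness of blow-ups and discreteness of frequencies for harmonic maps into trees and the thin obstacle problem in dimension three}
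\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blow-ups of solutions to the thin obstacle problem, and of harmonic maps into trees, are known to be unique at special frequencies, where the homogeneous solutions can be classified. We prove that in dimension three the blow-up is unique at every point and that the set of possible frequencies has no finite accumulation point. The same conclusions hold for spectral optimal partitions. We also show that the degrees of the homogeneous $\ZZ/2$ harmonic functions on $\RR^3$ studied by Taubes and Wu form a discrete set. No classification of homogeneous solutions is used. Instead, we prove a {\L}ojasiewicz--Simon gradient inequality for tree-valued maps on the two-sphere. Although the energy function is not analytic, we show that its finite-dimensional reduction is definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, even where branch points collide.
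\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For $N\geq2$, let
\[
T_N:=\{y\in[0,\infty)^N: y_iy_j=0\text{ for }i\neq j\}
\]
be the star with $N$ legs, with its path metric $d(y,y')=\sum_j|y_j-y_j'|$. Given a smooth Riemannian manifold $(X,g)$ and $b\in\RR^N$, we consider the energy function
\begin{equation}\label{eq:energy}
\sE(u):=\int_X\Big(|\nabla u|^2-\sum_{j=1}^Nb_ju_j^2\Big)\,d\mathrm{vol}_g
\end{equation}
on maps $u\in H^1(X;\RR^N)$ with values in $T_N$. We call $u$ a \emph{local minimizer} if every point has a neighborhood in which no compactly supported change of $u$ lowers the energy. When $b=0$, these are the local models for the harmonic maps into locally finite trees of Gromov and Schoen \cite{GS}. Solutions of the thin obstacle (Signorini) problem give local minimizers with $N=3$ and $b=0$, and spectral optimal partitions give local minimizers with $b\neq0$; see Section \ref{subsec:applications}.

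Suppose that $u(x_0)=0$. Normalized rescalings of $u$ about $x_0$ converge along subsequences to homogeneous maps, called \emph{blow-ups} or \emph{tangent maps}, whose common degree $\lambda$ is the \emph{frequency} at $x_0$. Two basic questions are whether the blow-up is independent of the subsequence and whether the possible frequencies form a discrete set. In dimension two the homogeneous solutions are explicit and both answers are affirmative; see \cite{CTV,HHT} and the survey \cite{FR}. From dimension three onward no classification is available. In this article we answer both questions in dimension three, the physical dimension of the Signorini problem.

For the thin obstacle problem, Athanasopoulos, Caffarelli, and Salsa \cite{ACS} analyzed the points of frequency $3/2$. Garofalo and Petrosyan \cite{GP} proved uniqueness at even integer frequencies, and Figalli, Ros-Oton, and Serra \cite{FRS} at odd ones. Colombo, Spolaor, and Velichkov \cite{CSV1} and Savin and Yu \cite{SY1} obtained rates of convergence at integer frequencies and showed that these frequencies are isolated. Franceschini and Savin \cite{FSav} excluded the intervals $(2k,2k+1)$. Building on the rectifiability theorem of Focardi and Spadaro \cite{FSpa}, Colombo, Spolaor, and Velichkov \cite{CSV3} proved uniqueness at almost every free boundary point. In dimension three, Savin and Yu \cite{SY2} treated the half-space solutions of frequency $7/2$.

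For maps into trees and optimal partitions, the regular part of the interface was described by Gromov and Schoen \cite{GS}, Caffarelli and Lin \cite{CL}, and Tavares and Terracini \cite{TT}, and Alper \cite{Alper} proved that the singular part is rectifiable. Soave and Terracini \cite{ST} showed that there are no frequencies in $(1,3/2)$. Ognibene and Velichkov \cite{OV} proved uniqueness at frequency $3/2$, together with a gap above that value.

Most of these results hold in all dimensions, but they concern particular frequencies or omit an exceptional set of points. We know of no earlier result that gives either uniqueness at all points or discreteness of all frequencies in a dimension greater than two.

Our approach is modeled on Feehan's study \cite{Feehan} of the Yang--Mills energy near a singular moduli space of flat connections, which develops ideas of {\L}ojasiewicz and Simon \cite{Simon}. In \cite{Feehan}, the critical points are neither classified nor assumed to be nondegenerate. Compactness and an analytic finite-dimensional model show that only finitely many critical values occur near the minimum, and a gradient inequality bounds the lengths of flow lines. The obstruction to doing the same for \eqref{eq:energy} is that the target is singular, so the energy is not analytic. We replace analyticity by three facts:
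\begin{enumerate}
\item[(i)] convexity along geodesics of $T_N$ reduces the energy on $S^2$ to a $C^1$ function $F$ of finitely many variables;
\item[(ii)] each value of $F$ is a critical value, with respect to the positions of boundedly many branch points, of the energy of a \emph{linear} problem for two-valued functions;
\item[(iii)] the energy of this linear problem is definable in $\RR_{\mathrm{an},\exp}$ as a function of the branch points, with no lower bound on their separation.
\end{enumerate}
Kurdyka's o-minimal version \cite{Kurdyka} of the {\L}ojasiewicz inequality then applies to $F$.

The correspondence between partitions of a surface and two-valued (Aharonov--Bohm) eigenfunctions is due to Helffer, Hoffmann-Ostenhof, Terracini, and their collaborators; see \cite{HH,BNNT}. The relation between criticality and the order of vanishing at branch points appears in \cite{BNNT,TW2}. L\'ena \cite{Lena} proved analytic dependence of simple eigenvalues on distinct poles, and asymptotics for two colliding poles are given in \cite{AFL}. Kaiser \cite{Kaiser} studied o-minimality of a different planar elliptic problem. The passage from a constrained gradient inequality to an epiperimetric inequality is an idea of Colombo, Spolaor, and Velichkov \cite{CSV2}. The main new ingredient here is (iii), together with its use through (i) and (ii).

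\subsection{Main results}

\subsubsection{Uniqueness of tangent maps}
We work under the following

\begin{hyp}[Local minimizers in dimension three]\label{hyp}
The manifold $(X,g)$ has dimension three, and either $b=0$ or $X$ is an open subset of Euclidean space. The map $u:X\to T_N$ is a local minimizer of \eqref{eq:energy}, with $u(x_0)=0$, that does not vanish identically on any neighborhood of $x_0$.
\end{hyp}

In normal coordinates centered at $x_0$, and with the round measure on $S^2$, set
\begin{equation}\label{eq:rescale}
H(r):=\int_{S^2}|u(r\theta)|^2\,d\theta,\qquad u_r(x):=\frac{u(rx)}{H(r)^{1/2}},\qquad c_r:=u_r|_{S^2}.
\end{equation}

\begin{mainthm}[Uniqueness of the tangent map at every point]\label{main:unique}
Under Hypothesis \ref{hyp}, there is an $r_0>0$ such that
\[
\int_0^{r_0}\|\partial_rc_r\|_{L^2(S^2)}\,dr<\infty.
\]
As $r\to0$, the maps $u_r$ converge locally uniformly on $\RR^3$ to a single nonzero homogeneous map.
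\end{mainthm}

A locally finite metric tree is isometric, near each of its points, to a neighborhood of the vertex of a star. Thus harmonic maps from Riemannian three-manifolds into such trees have unique tangent maps everywhere.

\subsubsection{Discreteness of frequencies}
For a finite set $A\subset S^2$ of even cardinality, let $L_A$ be the flat Euclidean line bundle over $S^2\setminus A$ with monodromy $-1$ around each point of $A$. We call $\mu$ a \emph{critical $\ZZ/2$ eigenvalue} if, for some $A$, there is a nonzero section $s$ of $L_A$ with
\[
-\Delta s=\mu s\quad\text{and}\quad \nabla s\in L^\infty.
\]
For $H^1$ eigensections, the second condition says that $|s|=O(\operatorname{dist}(\cdot,A)^{3/2})$. If $\mu=\lambda(\lambda+1)$, the forms $d(r^\lambda s)$ are the models for singularities of $\ZZ/2$ harmonic one-forms introduced by Taubes and Wu \cite{TW1,TW2} and studied further by Chen and He \cite{CH}.

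\begin{mainthm}[Discreteness of critical eigenvalues and frequencies]\label{main:discrete}
Every bounded interval contains only finitely many critical $\ZZ/2$ eigenvalues. Under Hypothesis \ref{hyp}, the frequency $\lambda$ of $u$ at $x_0$ is such that $\lambda(\lambda+1)$ is a critical $\ZZ/2$ eigenvalue. Hence all frequencies lie in one closed discrete subset of $\RR$, independent of $X$, $g$, $N$, $b$, and $u$.
\end{mainthm}

\subsubsection{The thin obstacle problem and optimal partitions}

\begin{maincor}[The Signorini problem in dimension three]\label{main:signorini}
Let $w\in H^1(B_1)$, where $B_1\subset\RR^3$, be even in $x_3$ and minimize the Dirichlet integral among functions with the same boundary values that are nonnegative on $\{x_3=0\}$. If $w\not\equiv0$, then at every point $x_0\in B_1\cap\{x_3=0\}$ with $w(x_0)=0$, the functions
\[
w(x_0+r\,\cdot\,)\big/\|w(x_0+r\,\cdot\,)\|_{L^2(S^2)}
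\]
converge locally uniformly as $r\to0$. The set of degrees of nonzero homogeneous solutions on $\RR^3$ has no finite accumulation point.
\end{maincor}

The case of a real analytic obstacle reduces locally to this one, by subtracting the even harmonic extension of the obstacle.

\begin{maincor}[Spectral optimal partitions in dimension three]\label{main:partition}
Let $\Omega\subset\RR^3$ be a bounded domain, and let $u\in H_0^1(\Omega;T_N)$ minimize $\int|\nabla u|^2$ subject to $\int u_j^2=1$ for all $j$. Then the conclusions of Theorems \ref{main:unique} and \ref{main:discrete} hold at every zero of $u$ in $\Omega$.
\end{maincor}

\subsubsection{A gradient inequality for tree-valued maps on the two-sphere}
Fix $\mu\geq0$. For $c\in H^1(S^2;T_N)$, let
\[
Q(c):=\int_{S^2}\big(|\nabla c|^2-\mu|c|^2\big).
\]
We use the same symbol for scalar functions and for sections of $L_A$. In place of the norm of the gradient we use the number $\sigma(c)\geq0$ given by
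\begin{equation}\label{eq:slope}
\sigma(c)^2:=\sup_{v\in H^1(S^2;T_N)}\Big(Q(c)-Q(v)-(\mu+1)\|d(c,v)\|_{L^2}^2\Big),
\end{equation}
which is the gain in one implicit Euler step of the gradient flow. A nonzero map $\varphi$ with $\sigma(\varphi)=0$ is an \emph{eigenmap} with eigenvalue $\mu$.

A \emph{{\L}ojasiewicz modulus} is a continuous nondecreasing function $\omega$ on $[0,\infty)$ with $0<\omega(t)\leq\sqrt t$ for $t>0$ and $\int_0^1dt/\omega(t)<\infty$. The classical examples behave like $t^\theta$ near zero, with $\theta\in[1/2,1)$.

\begin{mainthm}[{\L}ojasiewicz--Simon inequality near an arbitrary eigenmap]\label{main:gradient}
For every eigenmap $\varphi$, there are an $\varepsilon>0$ and a {\L}ojasiewicz modulus $\omega$ such that
\[
\sigma(c)\geq\omega(|Q(c)|)\quad\text{for all }c\in H^1(S^2;T_N)\text{ with }\|c-\varphi\|_{L^\infty}<\varepsilon.
\]
\end{mainthm}

\begin{rmk}[Scope of the results]
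We do not show that $\omega$ can be taken to be a power, so Theorem \ref{main:unique} gives no explicit rate. The proofs use the finiteness of the branch set on $S^2$ and do not extend as they stand to domains of dimension four or more.
\end{rmk}

\subsection{Outline}
Section \ref{sec:prelim} collects background on maps into stars and on o-minimality. Section \ref{sec:linear} introduces the linear problem, and Section \ref{sec:definable} proves that its energy is definable. We prove Theorem \ref{main:discrete} in Section \ref{sec:discrete} and Theorem \ref{main:gradient} in Section \ref{sec:gradient}. Section \ref{sec:unique} contains the proofs of Theorem \ref{main:unique} and the two corollaries.

\section{Preliminaries}\label{sec:prelim}
We write $\|f\|_{H^1}^2=\int(|\nabla f|^2+|f|^2)$. The constant $C$ may change from line to line.

\subsection{Geodesic interpolation and an energy comparison}
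For $y\in T_N$, let $\beta_j(y):=y_j-\sum_{k\neq j}y_k$. Given $T_N$-valued $H^1$ maps $u,v$, the pointwise geodesic from $u$ to $v$ is the $H^1$ map with components
\[
u^t_j:=\big((1-t)\beta_j(u)+t\beta_j(v)\big)^+,\qquad t\in[0,1].
\]
On the set where both $u$ and $v$ lie in the union of the legs $i$ and $j$, this is linear interpolation in the coordinate $y_i-y_j$, and the remaining components have zero gradient almost everywhere. Therefore, with $d=d(u,v)$,
\begin{equation}\label{eq:pointwise}
\begin{aligned}
|u^t|^2&=(1-t)|u|^2+t|v|^2-t(1-t)d^2,\\
|\nabla u^t|^2&=(1-t)|\nabla u|^2+t|\nabla v|^2-t(1-t)|\nabla d|^2
\end{aligned}
\end{equation}
almost everywhere. On $S^2$ this gives
\begin{equation}\label{eq:convex}
Q(u^t)=(1-t)Q(u)+tQ(v)-t(1-t)Q(d).
\end{equation}

If $\varphi$ is an eigenmap, then $Q(\varphi^t)\geq Q(\varphi)-O(t^2)$ along every geodesic from $\varphi$. By \eqref{eq:convex}, $Q(v)-Q(\varphi)\geq Q(d(\varphi,v))$ for all $v$. The choices $v=0$ and $v=2\varphi$ show that $Q(\varphi)$ vanishes. Thus
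\begin{equation}\label{eq:eigenmap}
Q(\varphi)=0\quad\text{and}\quad Q(v)\geq Q(d(\varphi,v))\quad\text{for all }v.
\end{equation}

\begin{lem}[Improvement of the homogeneous extension]\label{lem:epi}
Let $\lambda>0$, $\mu=\lambda(\lambda+1)$, and $\kappa:=\int_0^1r^{2\lambda}(1-r)\,dr$. For $c\in H^1(S^2;T_N)$,
\[
\inf_w\int_{B_1}|\nabla w|^2\leq\lambda\|c\|_{L^2}^2+\frac{Q(c)}{2\lambda+1}-\kappa^2\sigma(c)^2,
\]
where $w$ ranges over the maps in $H^1(B_1;T_N)$ with trace $c$. If $c\neq0$ and $r^\lambda c$ minimizes the Dirichlet integral, then $c$ is an eigenmap.
\end{lem}

\begin{proof}
Fix $v$, let $d=d(c,v)$, and let $I$ denote the expression under the supremum in \eqref{eq:slope}. Since $Q(d)\geq-\mu\|d\|_{L^2}^2$, identity \eqref{eq:convex} gives
\[
Q(c^t)\leq Q(c)-t\big(I+\|d\|_{L^2}^2\big).
\]
For $w=r^\lambda c^{t(r)}$ with $t(1)=0$, integration by parts in $r$ yields
\[
\int_{B_1}|\nabla w|^2=\lambda\|c\|_{L^2}^2+\int_0^1r^{2\lambda}\Big(Q(c^{t(r)})+r^2t'(r)^2\|d\|_{L^2}^2\Big)\,dr.
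\]
With $t(r)=\kappa(1-r)$, the last integral is at most $Q(c)/(2\lambda+1)-\kappa^2I$. Taking the supremum over $v$ proves the inequality. With $t\equiv0$, the integral equals $Q(c)/(2\lambda+1)$, which gives the final assertion.
\end{proof}

\subsection{Regularity and existence of blow-ups}
For a test function $\eta\geq0$ and $t>0$, we use two variations of a $T_N$-valued map $u$:
\begin{enumerate}
\item[(V1)] replace $u_j$ by $(u_j-t\eta)^+$;
\item[(V2)] replace $u_j$ by $(\beta_j(u)+t\eta)^+$, and $u_k$ by $(u_k-t\eta)^+$ for all $k\neq j$.
\end{enumerate}
Both move $u$ a distance at most $t\eta$. Variation (V2) adds $t\eta$ to $\beta_j(u)$, and $|\nabla u|=|\nabla\beta_j(u)|$. Let $V_1,\dots,V_N$ be smooth functions. If none of these variations lowers $\int(|\nabla u|^2-\sum V_ku_k^2)$ by more than $O(t^2)$, then, for every $j$,
\begin{equation}\label{eq:classS}
-\Delta u_j\leq V_ju_j,\qquad-\Delta\beta_j(u)\geq V_ju_j-\sum_{k\neq j}V_ku_k.
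\end{equation}

\begin{thm}[Regularity of segregated solutions]\label{thm:regularity}
(See Conti, Terracini, and Verzini \cite{CTV} and Tavares and Terracini \cite[Theorem 1.1 and Section 8]{TT}.)
A $T_N$-valued $H^1$ solution of \eqref{eq:classS} on a Euclidean domain is locally Lipschitz. Unless it vanishes identically, its zero set has empty interior. In dimension two, every point outside a locally finite set has a neighborhood on which all but at most two components vanish.
\end{thm}

We apply the last assertion on $S^2$ by using conformal charts.

\begin{thm}[Frequency and compactness of rescalings]\label{thm:blowup}
(See Gromov and Schoen \cite[Sections 2 and 3]{GS} when $b=0$, and \cite[Sections 2 and 3]{TT} in the Euclidean case.)
Under Hypothesis \ref{hyp}, the map $u$ is locally Lipschitz, $H(r)>0$ for small $r$, and
\[
\sN(r):=\frac1{rH(r)}\int_{B_r}|\nabla u|^2\,d\mathrm{vol}_g
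\]
has a limit $\lambda\in[1,\infty)$ as $r\to0$. Every sequence $r_k\to0$ has a subsequence along which $u_{r_k}$ converges locally uniformly to a Dirichlet-minimizing map $r^\lambda\varphi(\theta)$ with $\|\varphi\|_{L^2}=1$.
\end{thm}

In the Euclidean case, \cite{TT} gives convergence locally uniformly and strongly in $H^1_{\mathrm{loc}}$. Minimality of the limit follows in the usual way, by joining a competitor to $u_{r_k}$ along geodesics across an annulus.

\subsection{Definable sets and Kurdyka's inequality}
Throughout, \emph{definable} means definable, with real parameters, in the structure $\RR_{\mathrm{an},\exp}$ generated by the exponential function and the restrictions of analytic functions to compact boxes. This structure is o-minimal by van den Dries and Miller \cite{DM}. Sets described by first-order formulas in definable sets are definable, and any finite family of definable sets admits a compatible finite decomposition into connected $C^1$ cells \cite[Chapters 3 and 7]{vdD}. We record three consequences of cell decomposition.
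\begin{enumerate}
\item[(O1)] If a definable set $Z\subset S\times\RR^k$ has finite fibers over a definable set $S$, then $S$ is a finite union of $C^1$ cells over each of which $Z$ is a finite disjoint union of graphs of definable $C^1$ maps.
\item[(O2)] A continuous map on $S$ whose graph lies in such a set $Z$ is definable. Indeed, on each cell it agrees with one of these maps, by connectedness.
\item[(O3)] A definable $C^1$ function on a $C^1$ cell has finitely many critical values, since it is constant on each $C^1$ cell of its critical set.
\end{enumerate}

\begin{thm}[Gradient inequality for definable functions]\label{thm:kurdyka}
(See Kurdyka \cite[Theorem 1]{Kurdyka}.)
Let $F$ be a definable $C^1$ function near $p_0\in\RR^m$, with $F(p_0)=0$. Then there is a {\L}ojasiewicz modulus $\omega$ such that $|\nabla F|\geq\omega(|F|)$ near $p_0$.
\end{thm}

Kurdyka's statement, applied to $F$ and $-F$, provides a bounded increasing definable $C^1$ function $\Psi$ on an interval $(0,t_0)$ such that $\Psi'(|F|)|\nabla F|\geq1$ where $0<|F|<t_0$. By definability, $\Psi'$ is monotone near zero. It therefore has a continuous nonincreasing integrable majorant there, which gives the form above. Note that every {\L}ojasiewicz modulus satisfies
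\begin{equation}\label{eq:superlinear}
\frac t{\omega(t)}\leq\int_0^t\frac{dt'}{\omega(t')}\to0\quad\text{as }t\to0.
\end{equation}

\section{A linear problem for two-valued functions on the sphere}\label{sec:linear}
In Section \ref{subsec:sections} we pass from maps into $T_N$ to sections of $L_A$ and bound the size of $A$. In Section \ref{subsec:reduced} we define the reduced energy of a configuration.

Let $H^1(L_A)$ be the space of locally $H^1$ sections with finite $H^1$ norm. Points have zero capacity. Hence $|s|\in H^1(S^2)$, with $|\nabla|s||=|\nabla s|$, and the sections that vanish near a given finite set are dense in $H^1(L_A)$.

\subsection{From tree-valued maps to sections}\label{subsec:sections}
In the next two lemmas, $D_1,\dots,D_m$ are disjoint closed geodesic disks in $S^2$, and $m=0$ is allowed. Their complement $U$ is connected.

\begin{lem}[The section associated with a segregated solution]\label{lem:section}
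Let $u:S^2\to T_N$ be a nonzero Lipschitz map that has no zeros on the disks $D_i$ and satisfies \eqref{eq:classS} on $U$ with all $V_j=\mu$. Then there are a finite set $A\subset u^{-1}(0)$ of even cardinality and a section $s\in H^1(L_A)$ such that $|s|=|u|$, $\nabla s$ is bounded, and $-\Delta s=\mu s$ on $U\setminus A$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:regularity} and compactness of $u^{-1}(0)\subset U$, there is a finite set $\Sigma\subset u^{-1}(0)$ such that, near each point of $U\setminus\Sigma$, all components but two vanish. Call these two $u_i$ and $u_j$. There $\beta_i(u)=-\beta_j(u)$, so $f=u_i-u_j$ solves $-\Delta f=\mu f$. It is a nonzero analytic germ, and is thus determined up to sign by $|f|=|u|$. Near the disks we use the germs $\pm|u|$.

These pairs of germs form a double cover of $S^2\setminus\Sigma$. They therefore define a flat line bundle with a tautological section $s$. Let $A\subset\Sigma$ be the set of points with monodromy $-1$. It has even cardinality, and the bundle extends to $L_A$. The equation extends across $\Sigma\setminus A$ because points have zero capacity.
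\end{proof}

\begin{lem}[Bound for the number of branch points]\label{lem:count}
Let $A\subset U$, and let $s\not\equiv0$ be a section of $L_A$ with bounded gradient that has no zeros on the disks $D_i$ and solves $-\Delta s=\mu s$ on $U\setminus A$. Then $|A|\leq2m+C(1+\mu)^2$, for a universal constant $C$.
\end{lem}

\begin{proof}
Near a point of $A$, take a conformal coordinate $z$ and put $z=w^2$. Then $s$ lifts to an odd solution of an equation $\Delta\tilde s+\tilde V\tilde s=0$ with analytic $\tilde V$. Its order of vanishing $k$ is odd, and $k\geq3$ because $\nabla s$ is bounded. By the local structure of nodal sets in the plane, $k$ nodal arcs of $s$ meet at the point. At any other zero, a positive even number of arcs meet.

Discarding closed nodal curves without crossings, we obtain a finite graph with $\nu\geq|A|$ vertices, all of degree at least three. It has at least $3\nu/2$ edges. By Euler's formula, $\{|s|>0\}$ has at least $\nu/2$ components.

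At most $m$ components meet the disks. If $W$ is any other component, then $f=|s|1_W$ belongs to $H^1(S^2)$ and satisfies $\int|\nabla f|^2=\mu\int f^2$. The Sobolev inequality gives
\[
\int f^2\leq|W|^{1/2}\|f\|_{L^4}^2\leq C|W|^{1/2}(1+\mu)\int f^2.
\]
This bounds the area of $W$ from below, so there are at most $C(1+\mu)^2$ such components.
\end{proof}

\subsection{The reduced energy of a configuration}\label{subsec:reduced}

\begin{lem}[Coercivity modulo finitely many averages]\label{lem:coercive}
Let $\Lambda\geq0$ and $M:=\Lambda+1$, and let $K\subset S^2$ be a closed set of measure zero. There are disjoint closed geodesic disks $D_1,\dots,D_m\subset S^2\setminus K$ with the following property. If $\mu\in[0,\Lambda]$, $f\in H^1(S^2)$, and $f=|f_i|$ on $D_i$ with $f_i\in H^1(D_i)$, then
\[
Q(f)+M\sum_{i=1}^m\frac1{|D_i|}\Big(\int_{D_i}f_i\Big)^2\geq\frac12\|f\|_{H^1}^2.
\]
\end{lem}

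\begin{proof}
Vitali's theorem provides finitely many disjoint closed disks in $S^2\setminus K$, of radius at most $\epsilon$, whose complement has area at most $\epsilon$. The Poincar\'e inequality on each disk and the Sobolev inequality on $S^2$ give
\[
\int f^2\leq\sum_i\frac1{|D_i|}\Big(\int_{D_i}f_i\Big)^2+C(\epsilon^2+\epsilon^{1/2})\|f\|_{H^1}^2.
\]
Since $Q(f)\geq\|f\|_{H^1}^2-M\int f^2$, it suffices to take $\epsilon$ small.
\end{proof}

Fix such disks, a compact semialgebraic set $Y\subset S^2$ disjoint from them, and an even integer $n\geq0$. Let
\[
S_n:=\{x=(a,\mu)\in Y^n\times[0,\Lambda]: a_i\neq a_j\text{ for }i\neq j\},
\]
and write $L_a$ for the bundle determined by $\{a_1,\dots,a_n\}$. A \emph{framing} $e$ is a choice of a parallel unit section $e_i$ of $L_a$ over each $D_i$. There are $2^m$ framings. Define $\ell^e(s)\in\RR^m$ by $\ell_i^e(s):=|D_i|^{-1/2}\int_{D_i}\langle s,e_i\rangle$. For $p\in\RR^m$, set
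\begin{equation}\label{eq:reduced}
E(x,e,p):=\min_{s\in H^1(L_a)}\Big(Q(s)+M|\ell^e(s)-p|^2\Big).
\end{equation}
By Lemma \ref{lem:coercive}, applied to $f=|s|$, this functional is coercive and strictly convex. Its minimizer is the unique weak solution of
\begin{equation}\label{eq:EL}
-\Delta s-\mu s=M\sum_i\big(p_i-\ell_i^e(s)\big)|D_i|^{-1/2}1_{D_i}e_i.
\end{equation}
The solution is linear in $p$, so $E(x,e,p)=\langle G(x,e)p,p\rangle$ for a symmetric $m\times m$ matrix $G(x,e)$.

\begin{lem}[First variation of the reduced energy]\label{lem:variation}
Locally in $x$, with the framing continued continuously, $G$ is a smooth function of $x$. If $s$ is the minimizer in \eqref{eq:reduced}, then
\[
G(x,e)p=M\big(p-\ell^e(s)\big)\quad\text{and}\quad\partial_\mu E=-\|s\|_{L^2}^2.
\]
If moreover $\nabla s$ is bounded, then $\partial_aE=0$.
\end{lem}

\begin{proof}
Move the points by a smooth family of diffeomorphisms supported away from the disks. Pulling back gives a smooth family of coercive quadratic functionals on a fixed Hilbert space. Hence the minimum is smooth, and its first derivatives can be computed with the minimizer held fixed. This gives the two formulas.

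It also expresses each derivative in $a$ as $\int\langle T,\nabla\xi\rangle$, where $\xi$ is a smooth vector field supported away from the disks and
\[
T=(|\nabla s|^2-\mu|s|^2)g_{S^2}-2\nabla s\otimes\nabla s.
\]
The tensor $T$ is divergence free away from the disks and the points $a_j$. If $T$ is bounded, its flux through small circles about these points tends to zero, and the integral vanishes.
\end{proof}

\section{Definability of the reduced energy}\label{sec:definable}
The set $S_n$ is not compact, so local regularity of $G$ gives no control on the number of critical values of $E$. This section provides that control.

\begin{prop}[Definability up to collisions of branch points]\label{prop:definable}
The set
\[
\sG_n:=\{(x,G(x,e)): x\in S_n,\ e\text{ a framing}\}
\]
is definable.
\end{prop}

We shall cut the sphere into annuli and perforated disks according to the way the points cluster. Section \ref{subsec:forms} introduces a class of quadratic forms that is stable under gluing, and Sections \ref{subsec:annuli} and \ref{subsec:clusters} show that the pieces belong to this class.

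\subsection{Admissible families of quadratic forms}\label{subsec:forms}

\begin{defn}[Tame maps and admissible families]
Let $S$ be a definable set. A map from $S$ to a Banach space is \emph{tame} if $S$ is a finite union of definable sets on each of which the map has the form $h\circ\chi$. Here $\chi$ is a bounded definable map into some $\RR^k$, and $h$ is a real analytic Banach-valued map on a neighborhood of the closure of the image of $\chi$.

A family $(R_x)_{x\in S}$ of quadratic forms on a fixed Hilbert space $\sH$ is \emph{admissible} if $S$ is a finite union of definable sets on each of which
\[
R_x(f)=\inf_{t\in\RR^l}\widehat R_x(f,t)
\]
for some $l$ and some tame family $\widehat R$ of bounded quadratic forms on $\sH\oplus\RR^l$.
\end{defn}

Tame maps have relatively compact range, and a finite tuple of tame maps is tame. The composition of a tame map with a map that is analytic near the closure of its range is tame. A tame map with finite-dimensional target is definable, because the closure of the image of $\chi$ is covered by finitely many compact boxes in the domain of $h$. It follows that \emph{an admissible family on a finite-dimensional space is definable}. Admissibility is preserved by sums, by composition with a fixed bounded linear map, and by definable changes of parameter.

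The auxiliary variables $t$ allow us to postpone minimization in finitely many directions. We need this because coercivity degenerates for functions that are constant on the inner boundary of a long annulus.

\begin{lem}[Partial minimization]\label{lem:schur}
Let $R$ be admissible on $\sH$, and let $\pi:\sH\to\sH'$ be a bounded linear surjection of Hilbert spaces. Suppose that $R_x(f)\geq c\|f\|^2$ on a closed subspace $\sH_0$ of finite codimension in $\ker\pi$, where $c>0$ and $\sH_0$ do not depend on $x$. If the forms $R_x'(f'):=\inf\{R_x(f):\pi f=f'\}$ are finite, then $R'$ is admissible.
\end{lem}

\begin{proof}
Identify $\sH$ with $\sH_0\oplus\sH'\oplus\RR^k$, so that $\pi$ is the projection onto $\sH'$. Write the self-adjoint operator of $\widehat R_x$ on $\sH_0\oplus(\sH'\oplus\RR^{k+l})$ in blocks $P_{00},P_{01},P_{10},P_{11}$. Since $\widehat R_x(f,0)\geq R_x(f)$, we have $P_{00}\geq c$, and this bound persists on the closure of the range. Minimizing over $\sH_0$ gives the form $P_{11}-P_{10}P_{00}^{-1}P_{01}$. It is tame because inversion is analytic, and its infimum over $\RR^{k+l}$ is $R_x'$.
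\end{proof}

\subsection{The energy of a long annulus}\label{subsec:annuli}
In a rescaled stereographic coordinate, the form $Q$ on a geodesic disk becomes
\begin{equation}\label{eq:diskform}
\int\big(|\nabla s|^2-V_\rho|s|^2\big),\qquad V_\rho(z):=\frac{4\mu\rho^2}{(1+\rho^2|z|^2)^2},
\end{equation}
on the Euclidean unit disk $\DD$. We take $\mu\in[0,\Lambda]$ and $0<\rho\leq\rho_0$, with $\rho_0$ small. The Poincar\'e inequality for $|s|$ then gives, for any set of branch points,
\begin{equation}\label{eq:diskcoercive}
\int_\DD\big(|\nabla s|^2-V_\rho|s|^2\big)\geq\frac12\int_\DD|\nabla s|^2\quad\text{if }s=0\text{ on }\partial\DD.
\end{equation}

On a circle that encloses $n$ branch points, a parallel trivialization identifies traces of sections with elements of
\[
\sH_n:=\{f\in H^{1/2}_{\mathrm{loc}}(\RR):f(\theta+2\pi)=(-1)^nf(\theta)\}.
\]
This identification is unique up to sign, and the sign does not affect a quadratic form. On an annulus we use one trivialization for both boundary circles. Let $P_{\delta,\rho,\mu}(f,f')$ be the minimum of \eqref{eq:diskform} over sections on $\{\delta<|z|<1\}$ with monodromy $(-1)^n$, outer trace $f$, and inner trace $f'$.

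\begin{lem}[Tameness of the annulus energy]\label{lem:annulus}
There are $\rho_0,\delta_0\in(0,1)$, depending only on $\Lambda$, such that $P$ is a tame family of forms on $\sH_n\oplus\sH_n$ for $(\delta,\rho,\mu)\in(0,\delta_0]\times(0,\rho_0]\times[0,\Lambda]$.
\end{lem}

\begin{proof}
The Fourier modes $e^{\pm ik\theta}$, with $k\in\frac12\ZZ$ and $k\geq0$, lead to the equation
\begin{equation}\label{eq:ode}
(r\partial_r)^2y-k^2y+\sum_{j\geq1}v_j(\rho r)^{2j}y=0,\qquad v_j=4\mu(-1)^{j-1}j.
\end{equation}
We allow complex $\mu$ with $|\mu|\leq\Lambda+1$, and fix $K_0$ such that $\sum_j|v_j|K_0^{-j}\leq1/2$ for all such $\mu$.

\step{1}{Frobenius series, uniformly in $k$}
We seek solutions
\[
r^kf_k(\rho r)\quad\text{and}\quad r^{-k}h_k(\rho r)+\gamma_k\rho^{2k}r^kf_k(\rho r)\log r,
\]
with $f_k(z)=\sum_{l\geq0}f_{k,l}z^{2l}$ and $h_k(z)=\sum_{l\geq0}h_{k,l}z^{2l}$. Take $f_{k,0}=1$ for all $k$ and $h_{k,0}=1$ for $k>0$. Take $h_{0,0}=0$ and $\gamma_0=1$, and take $\gamma_k=0$ for $k\notin\ZZ$. For $l\geq1$, the recursions are
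\begin{align*}
4l(l+k)f_{k,l}&=-\sum_{j=1}^lv_jf_{k,l-j},\\
4l(l-k)h_{k,l}&=-\sum_{j=1}^lv_jh_{k,l-j}-2(2l-k)\gamma_kf_{k,l-k},
\end{align*}
where the last term is present only when $k\in\ZZ$ and $l\geq k$. For an integer $k\geq1$, the equation with $l=k$ determines $\gamma_k$, and we put $h_{k,k}=0$.

Since $|l-k|\geq1/2$ for $l\neq k$, induction on $l$ gives
\[
|f_{k,l}|\leq\tfrac18K_0^l\quad(l\geq1),\qquad|\gamma_k|\leq\tfrac14K_0^k\quad(k>0),\qquad|h_{k,l}|\leq K_0^l.
\]
All coefficients are polynomials in $\mu$. Thus $f_k$, $h_k$, their first derivatives, and $\gamma_kz^{2k}$ are holomorphic in $(\mu,z)$ and bounded, uniformly in $k$, for $|z|^2<1/(2K_0)$.

\step{2}{Boundary values}
We use the following basis of solutions of \eqref{eq:ode}:
\begin{align*}
y_k^+&=r^kf_k(\rho r),\\
y_k^-&=\delta^k\big(r^{-k}h_k(\rho r)+\gamma_k\rho^{2k}r^kf_k(\rho r)\log r\big)\quad(k>0),\\
y_0^-&=\big(h_0(\rho r)+f_0(\rho r)\log r\big)/\log\delta.
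\end{align*}
Let $\mathsf D_k$ be the $2\times2$ matrix of values of $y_k^\pm$ at $r=1$ and $r=\delta$. Let $\mathsf N_k$ be the corresponding matrix for $(1+k)^{-1}r\partial_ry_k^\pm$. Introduce the definable functions
\[
\xi=\delta^{1/2},\qquad\eta=\delta\log\delta,\qquad\zeta=1/\log\delta.
\]
We have $\delta^k=\xi^{2k}$, and $\delta^{2k}\log\delta=\xi^{4k-2}\eta$ for integers $k\geq1$. By Step 1, the entries of $\mathsf D_k$ and $\mathsf N_k$ are therefore holomorphic functions of $(\mu,\rho,\xi,\eta,\zeta)$, bounded uniformly in $k$, for $|\mu|<\Lambda+1$ and $(\rho,\xi,\eta,\zeta)$ in a fixed polydisk about the origin.

At the center of this polydisk, $\mathsf D_k$ is the identity for $k>0$, and $\mathsf D_0=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. By the Cauchy estimates, the matrices $\mathsf N_k\mathsf D_k^{-1}$ are holomorphic and uniformly bounded after the polydisk is shrunk, independently of $k$. By the Cauchy estimates again, they form a holomorphic map into the Banach space of bounded sequences of matrices.

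\step{3}{The quadratic form}
The energy of a solution $y(r)e^{\pm ik\theta}$ is $2\pi[r\partial_ry\cdot\bar y]_\delta^1$. Hence $P$ is diagonal in the Fourier modes, with blocks
\[
2\pi(1+k)\operatorname{diag}(1,-1)\,\mathsf N_k\mathsf D_k^{-1}.
\]
The weight $1+k$ is that of the $H^{1/2}$ norm. Thus $P$ is an analytic function of $(\mu,\rho,\xi,\eta,\zeta)$ with values in the bounded forms. For small $\rho_0$ and $\delta_0$, these parameters stay in a compact subset of its domain.
\end{proof}

\subsection{Induction on the number of branch points}\label{subsec:clusters}
Let $n\geq1$, and let $a_1,\dots,a_n$ be distinct points with $a_1=0$ and $|a_j|\leq1/2$. Let $R^n_{a,\rho,\mu}(f)$ be the minimum of \eqref{eq:diskform} over $H^1$ sections on $\DD$ with monodromy $-1$ around each $a_j$ and trace $f\in\sH_n$. We call this the \emph{disk problem}, with parameter $x=(a,\rho,\mu)$. The \emph{sphere problem} refers to the form $Q$ on $H^1(L_a)$, with parameter $x\in S_n$.

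\begin{lem}[Removal of clusters]\label{lem:perforate}
In either problem, let $x^0$ be a point in the closure of the parameter set at which no more than $n'$ of the points coincide. Assume that $R^1,\dots,R^{n'}$ are admissible. Then, for parameters $x$ in a semialgebraic neighborhood of $x^0$, there are
\begin{enumerate}
\item a domain $\Omega_x$, obtained by removing disjoint small disks that contain all the points $a_j$;
\item uniformly bi-Lipschitz diffeomorphisms $\Phi_x:\Omega_0\to\Omega_x$ from a fixed domain, equal to the identity near $\partial\DD$ in the disk problem and near the disks $D_i$ in the sphere problem;
\item isomorphisms of $\Phi_x^*L_a$ with a fixed flat bundle $L_0$.
\end{enumerate}
Moreover, the forms
\[
B_x(s):=\min\{\text{energy of }\tilde s\text{ on the whole surface}:\Phi_x^*\tilde s=s\}
\]
make up an admissible family on $H^1(\Omega_0;L_0)$.
\end{lem}

\begin{proof}
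Consider the disk problem first. Group the indices according to which points coincide at $x^0$. Choose one index in the $k$th group, let $z_k$ be the corresponding point of $a$, and set
\[
\iota_{k,x}(w):=\frac{z_k+\epsilon w}{1-\rho^2\epsilon\bar z_kw}.
\]
Up to rescaling of the coordinates, this is a rotation of the sphere. It therefore pulls $V_\rho|dz|^2$ back to $V_{\epsilon\rho}|dw|^2$. Fix $\epsilon\in(0,\rho_0]$ so small that the sets $\iota_{k,x^0}(\{|w|\leq2\})$ are disjoint and contained in $\DD$.

For $x$ near $x^0$, let $\Omega_x$ be the complement of the disks $\iota_{k,x}(\overline\DD)$, and put $\Omega_0=\Omega_{x^0}$. The preimage $a^{(k)}$ of the $k$th group under $\iota_{k,x}$ contains $0$, lies in $\{|w|\leq1/2\}$, and depends semialgebraically on $x$. Choose fixed cutoff functions $\chi_k$, equal to one near $\iota_{k,x^0}(\overline\DD)$ and supported in $\iota_{k,x^0}(\{|w|<2\})$. Define
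\[
\Phi_x(z):=z+\sum_k\chi_k(z)\big(\iota_{k,x}\circ\iota_{k,x^0}^{-1}(z)-z\big).
\]
This is an analytic $C^1$-valued function of $x$ that equals the identity at $x^0$. It is therefore a diffeomorphism for nearby $x$, and it carries $\Omega_0$ to $\Omega_x$. The isomorphism class of the pulled-back bundle depends only on the parities of the sizes $n_k$ of the groups.

The pull-back to $\Omega_0$ of the energy on $\Omega_x$ has coefficients that are analytic $L^\infty$-valued functions of $x$ in a full neighborhood of $x^0$. It is thus tame on a smaller neighborhood. The form $B_x$ is the sum of this form and the forms
\[
R^{n_k}_{a^{(k)},\epsilon\rho,\mu}\big(s\circ\iota_{k,x^0}|_{\partial\DD}\big),
\]
so it is admissible.

For the sphere problem, use the same formulas with $\rho=1$, in a stereographic chart centered at each cluster point of $x^0$. Take $\epsilon$ small enough to avoid the disks $D_i$.
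\end{proof}

\begin{lem}[Admissibility of the disk energy]\label{lem:disk}
The family $R^n$ is admissible for every $n\geq1$.
\end{lem}

\begin{proof}
For $n=1$, the space of sections is fixed and \eqref{eq:diskform} is analytic in $(\rho,\mu)$. By \eqref{eq:diskcoercive}, Lemma \ref{lem:schur} applies to the trace map. Now let $n\geq2$, assume the result for fewer points, and put $\delta:=2\max_j|a_j|$.

Suppose first that $\delta\geq\delta_0$. The closure of this parameter set is compact, and at none of its points do all the $a_j$ coincide. It is therefore covered by finitely many of the neighborhoods in Lemma \ref{lem:perforate}. On each of them, \eqref{eq:diskcoercive} shows that $B_x$ is uniformly coercive on the sections that vanish on $\partial\DD$. Lemma \ref{lem:schur} shows that $R^n$ is admissible for $\delta\geq\delta_0$.

Suppose next that $\delta<\delta_0$. Cutting along $|z|=\delta$ gives
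\[
R^n_{a,\rho,\mu}(f)=\min_{f'\in\sH_n}\Big(P_{\delta,\rho,\mu}(f,f')+R^n_{a/\delta,\delta\rho,\mu}(f')\Big).
\]
The rescaled configuration $a/\delta$ falls under the first case. By Lemma \ref{lem:annulus}, the form in parentheses is thus admissible. When $f=0$, it is the energy of a section $\tilde s$ that vanishes on $\partial\DD$. By \eqref{eq:diskcoercive} and separation of variables, it is at least
\[
\frac12\int_{\delta<|z|<1}|\nabla\tilde s|^2\geq\pi\sum_k|k|\,|f'_k|^2,
\]
where $f'=\sum_kf'_ke^{ik\theta}$. This is uniform coercivity on all of $\sH_n$ when $n$ is odd, and on the functions of mean zero when $n$ is even. Lemma \ref{lem:schur} completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:definable}]
By Lemma \ref{lem:disk}, the compact closure of $S_n$ is covered by finitely many of the neighborhoods in Lemma \ref{lem:perforate}. On one such neighborhood, the framings of $L_a$ correspond to the $2^m$ framings $e$ of $L_0$. For each of these, the family
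\[
(s,p)\mapsto B_x(s)+M|\ell^e(s)-p|^2
\]
is admissible on $H^1(\Omega_0;L_0)\oplus\RR^m$. By Lemma \ref{lem:coercive}, it is uniformly coercive on $\{p=0\}$. Lemma \ref{lem:schur} shows that its minimum over $s$, which is $\langle G(x,e)p,p\rangle$, is an admissible family on $\RR^m$ and hence definable. Thus $\sG_n$ is a finite union of graphs of definable maps.
\end{proof}

By (O1), the set $\sG_n$ is the union of the graphs of finitely many definable $C^1$ maps $G_\nu$, each defined on a $C^1$ cell $C_\nu\subset S_n$, with disjoint graphs over a common cell. Put
\[
E_\nu(x,p):=\langle G_\nu(x)p,p\rangle.
\]
Near any given point of a cell, a continuous local branch of $G(\cdot,e)$ agrees on that cell with one of the $G_\nu$. Lemma \ref{lem:variation} therefore yields the following statement, which is all that we use below.

\begin{lem}[Solutions with bounded gradient are stratified critical points]\label{lem:strata}
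If $s$ solves \eqref{eq:EL} for some $x\in S_n$, $e$, and $p$, and $\nabla s$ is bounded, then there is an index $\nu$ such that $x\in C_\nu$, $G_\nu(x)=G(x,e)$, and
\[
d_xE_\nu(x,p)=-\|s\|_{L^2}^2\,d\mu\quad\text{on }T_xC_\nu.
\]
\end{lem}

\section{Discreteness of critical eigenvalues and frequencies}\label{sec:discrete}
We now combine compactness with the constancy of the eigenvalue along cells of the critical set.

\begin{proof}[Proof of Theorem \ref{main:discrete}]
Suppose that $\mu_k\in[0,\Lambda]$ are infinitely many distinct critical $\ZZ/2$ eigenvalues, with sections $s_k$ and branch sets $A_k$. Lemma \ref{lem:count}, with $m=0$, bounds $|A_k|$. After passing to a subsequence and ordering the points, we may regard $A_k$ as a point $a^k\in(S^2)^n$, with $n$ fixed and $a^k\to a^\infty$.

Apply Lemma \ref{lem:coercive} with $K$ the set of points of $a^\infty$, and let $Y$ be a compact semialgebraic neighborhood of $K$ disjoint from the disks. Then $x_k=(a^k,\mu_k)\in S_n$ for large $k$. Choose any framings, and set $p_k=\ell^e(s_k)$. Then $s_k$ solves \eqref{eq:EL}. By Lemmas \ref{lem:variation} and \ref{lem:strata}, the point $(x_k,p_k)$ belongs to one of the finitely many definable sets
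\begin{multline*}
Z_\nu:=\big\{(x,p)\in C_\nu\times\RR^m: G_\nu(x)p=0\text{ and}\\
d_xE_\nu(x,p)=-\tau\,d\mu\text{ on }T_xC_\nu\text{ for some }\tau>0\big\}.
\end{multline*}
Both $E_\nu$ and $\partial_pE_\nu$ vanish on $Z_\nu$. Along any $C^1$ curve in $Z_\nu$ we therefore have $0=\dot E_\nu=-\tau\dot\mu$. Hence $\mu$ is constant on each of the finitely many $C^1$ cells of $Z_\nu$. This contradicts the choice of the $\mu_k$ and proves the first assertion.

Under Hypothesis \ref{hyp}, let $r^\lambda\varphi$ be a blow-up given by Theorem \ref{thm:blowup}. By Lemma \ref{lem:epi}, $\varphi$ is an eigenmap with eigenvalue $\mu=\lambda(\lambda+1)$. Since $\sigma(\varphi)=0$, the variations (V1) and (V2) lower $Q$ by at most $O(t^2)$. Thus $\varphi$ satisfies \eqref{eq:classS} on $S^2$ and is Lipschitz. Lemma \ref{lem:section}, with $m=0$, shows that $\mu$ is a critical $\ZZ/2$ eigenvalue.
\end{proof}

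\section{The {\L}ojasiewicz--Simon inequality near an eigenmap}\label{sec:gradient}
We reduce $Q$ to a function of finitely many variables, prove that this function is definable, and transfer Kurdyka's inequality back to $Q$.

\begin{proof}[Proof of Theorem \ref{main:gradient}]
As in Section \ref{sec:discrete}, the eigenmap $\varphi$ is Lipschitz and $|\varphi|$ is the norm of an eigensection. Its zero set $K$ is therefore closed and of measure zero. Choose disks $D_i$ by Lemma \ref{lem:coercive} with $\Lambda=\mu$, so that $M=\mu+1$. Choose slightly larger concentric open disks with $D_i\subset D_i'\Subset D_i''\Subset S^2\setminus K$ and with the $D_i''$ disjoint. On $D_i''$, a single component $\varphi_{j(i)}$ is positive.

\step{1}{Finite-dimensional reduction}
Let $\sK$ be the set of maps in $H^1(S^2;T_N)$ that take values in the leg $j(i)$ almost everywhere on $D_i$, for every $i$. This set is weakly closed, contains $0$ and $\varphi$, and is stable under geodesic interpolation. Define $\ell:\sK\to\RR^m$ by $\ell_i(u):=|D_i|^{-1/2}\int_{D_i}u_{j(i)}$. This map is affine along geodesics, and $|\ell(u)-\ell(v)|\leq\|d(u,v)\|_{L^2}$. Set
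\[
J_p(u):=Q(u)+M|\ell(u)-p|^2,\qquad F(p):=\inf_\sK J_p.
\]
For $u,v\in\sK$, Lemma \ref{lem:coercive} with $f=d(u,v)$ and $f_i=u_{j(i)}-v_{j(i)}$ gives
\begin{equation}\label{eq:coerciveK}
Q(d(u,v))+M|\ell(u)-\ell(v)|^2\geq\tfrac12\|d(u,v)\|_{H^1}^2.
\end{equation}
Combining this with \eqref{eq:convex}, we obtain
\begin{equation}\label{eq:strong}
J_p(u^t)\leq(1-t)J_p(u)+tJ_p(v)-\tfrac12t(1-t)\|d(u,v)\|_{H^1}^2.
\end{equation}

By \eqref{eq:coerciveK} with $v=0$, the functional $J_p$ is coercive. It thus has a minimizer $U_p\in\sK$, and \eqref{eq:strong} gives
\begin{equation}\label{eq:growth}
J_p(v)-F(p)\geq\tfrac12\|d(U_p,v)\|_{H^1}^2\quad\text{for all }v\in\sK.
\end{equation}
Adding the inequalities \eqref{eq:growth} for $(p,U_{p'})$ and $(p',U_p)$ yields
\begin{equation}\label{eq:lipschitz}
\|d(U_p,U_{p'})\|_{H^1}\leq2M|p-p'|.
\end{equation}
From $F(p')\leq J_{p'}(U_p)$, the same inequality with $p$ and $p'$ interchanged, and \eqref{eq:lipschitz}, we see that $F$ is $C^1$, with
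\begin{equation}\label{eq:gradF}
\nabla F(p)=2M\big(p-\ell(U_p)\big).
\end{equation}
Let $p_0=\ell(\varphi)$. By \eqref{eq:eigenmap} and \eqref{eq:coerciveK}, we have $U_{p_0}=\varphi$ and $F(p_0)=0$.

\step{2}{The minimizers solve the linear problem}
Fix $i$ and write $j=j(i)$. Variation (V2), with $\eta$ supported in $D_i''$, preserves $\sK$. Therefore
\begin{equation}\label{eq:super}
(-\Delta-\mu)\beta_j(U_p)\geq M\big(p_i-\ell_i(U_p)\big)|D_i|^{-1/2}1_{D_i}\quad\text{on }D_i''.
\end{equation}
On this disk, $(-\Delta-\mu)\varphi_j=0$. By \eqref{eq:lipschitz}, the function $h=\varphi_j-\beta_j(U_p)$ satisfies
\[
(-\Delta-\mu)h\leq C|p-p_0|\quad\text{and}\quad\|h\|_{L^2(D_i'')}\leq C|p-p_0|.
\]
The local maximum principle \cite[Theorem 8.17]{GT} gives $h\leq C|p-p_0|$ on $D_i'$. Hence, for $p$ in a small open ball $O$ about $p_0$, the $j$th component of $U_p$ has a positive lower bound on $D_i'$. Variations of either sign are then allowed there, so equality holds in \eqref{eq:super} on $D_i'$. In particular, $U_p$ is $C^1$ on $D_i'$.

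Away from the disks $D_i$, both (V1) and (V2) are allowed, so \eqref{eq:classS} holds there. Thus $U_p$ is Lipschitz on $S^2$. Lemma \ref{lem:section} provides a set $A\subset Y:=S^2\setminus\bigcup D_i'$ and a section $s$ of $L_A$ with $|s|=|U_p|$ and bounded gradient. By Lemma \ref{lem:count}, $n=|A|$ is at most a number $n_0$ that does not depend on $p\in O$.

With the framing $e_i=s/|s|$, we have $\ell^e(s)=\ell(U_p)$, and $s$ solves \eqref{eq:EL} away from $A$. It is a weak solution in $H^1(L_A)$ because points have zero capacity. Writing $a$ for an ordering of $A$, we conclude that
\begin{equation}\label{eq:FE}
F(p)=E\big((a,\mu),e,p\big).
\end{equation}

\step{3}{Definability of $F$}
For each even $n\leq n_0$, choose the cells $C_\nu$ of Lemma \ref{lem:strata} to be compatible with the slice of $S_n$ on which the last coordinate equals our fixed $\mu$. Keep only the cells in that slice, so that $d\mu=0$ on each of them. Let $Z\subset O\times\RR$ be the set of pairs $(p,t)$ such that $t$ is a critical value of one of the finitely many functions $E_\nu(\cdot,p):C_\nu\to\RR$ so obtained.

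The set $Z$ is definable, and its fibers over $O$ are finite by (O3). By \eqref{eq:FE} and Lemma \ref{lem:strata}, it contains the graph of $F|_O$. Since $F$ is continuous, (O2) shows that $F|_O$ is definable. After shrinking $O$, Theorem \ref{thm:kurdyka} provides a {\L}ojasiewicz modulus $\omega_0$ with
\begin{equation}\label{eq:KLF}
|\nabla F|\geq\omega_0(|F|)\quad\text{on }O.
\end{equation}

\step{4}{The inequality for $Q$}
If $\|c-\varphi\|_{L^\infty}$ is small, then $c\in\sK$ and $p:=\ell(c)\in O$. Since $J_p(c)=Q(c)$, inequality \eqref{eq:growth} gives
\[
I:=Q(c)-F(p)\geq\tfrac12\|d(c,U_p)\|_{H^1}^2.
\]
Along the geodesic from $c$ to $U_p$, we have $Q(c^t)\leq J_p(c^t)\leq Q(c)-tI$ by \eqref{eq:strong}. Taking $v=c^t$ with $t=1/(4M)$ in \eqref{eq:slope}, we find
\[
\sigma(c)^2\geq tI-2Mt^2I=\frac I{8M}.
\]
With \eqref{eq:gradF}, it follows that
\[
|\nabla F(p)|\leq2M\sqrt{2I}\leq8M^{3/2}\sigma(c),\qquad|Q(c)|\leq|F(p)|+8M\sigma(c)^2.
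\]
One of the two terms in the last sum is at least $|Q(c)|/2$. By \eqref{eq:KLF}, the theorem holds with
\[
\omega(t):=\min\left\{\frac{\omega_0(t/2)}{8M^{3/2}},\ \Big(\frac t{16M}\Big)^{1/2}\right\}.\qedhere
\]
\end{proof}

\section{Uniqueness of blow-ups}\label{sec:unique}
In Section \ref{subsec:length} we bound the length of the path $r\mapsto c_r$, with the frequency playing the role of the energy along a gradient flow. In Section \ref{subsec:applications} we deduce the two corollaries.

\subsection{Finite length of the path of normalized traces}\label{subsec:length}

\begin{proof}[Proof of Theorem \ref{main:unique}]
Let $\lambda$ be the frequency and $\mu=\lambda(\lambda+1)$. By Theorem \ref{thm:blowup} and Lemma \ref{lem:epi}, as $r\to0$ the maps $c_r$ approach, in $C^0$, a compact set of eigenmaps with eigenvalue $\mu$. Cover that set by finitely many of the neighborhoods in Theorem \ref{main:gradient}, and let $\omega$ be the minimum of their moduli. Then
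\begin{equation}\label{eq:uniformKL}
\sigma(c_r)\geq\omega(|Q(c_r)|)\quad\text{for all small }r.
\end{equation}
Since $u$ is locally Lipschitz, so are $H$, $\sN$, and the path $r\mapsto c_r\in L^2(S^2)$, for $r>0$. The relations below hold for almost every small $r$.

\step{1}{Frequency identities}
Set
\[
D:=\int_{B_r}|\nabla u|^2\,d\mathrm{vol}_g,\qquad\nu:=\frac{rH'}{2H},\qquad y:=\|r\partial_rc_r\|_{L^2}^2.
\]
Because $\|c_r\|_{L^2}=1$,
\[
\alpha:=\frac1H\int_{S^2}|r\partial_ru(r\theta)|^2\,d\theta=\nu^2+y.
\]
In normal coordinates, the metric is Euclidean up to $O(r^2)$ and $\nabla(r\partial_r)=\mathrm{Id}+O(r^2)$. By Theorem \ref{thm:blowup}, $\sN$ is bounded and $\int_{B_r}|u|^2\leq Cr^3H$.

The variations $(1+t\eta)u$ and the radial variations of the domain give, respectively,
\begin{gather*}
D=\int_{\partial B_r}u\cdot\partial_ru+O(r^3H),\\
r\int_{\partial B_r}\big(|\nabla u|^2-2|\partial_ru|^2\big)=D+O(r^3H).
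\end{gather*}
The first identity says that $\nu=\sN+O(r^2)(1+\sqrt\alpha)$, and in particular $\alpha\leq C(1+y)$. Write $\mathcal R$ for any quantity bounded in absolute value by $Cr^2(1+y)$. Then $\nu^2=\sN^2+\mathcal R$ and $\nu\sN=\sN^2+\mathcal R$. The second identity and the coarea formula give
\[
D'/H=\sN+2\alpha+\mathcal R,\qquad D'/H=\alpha+\|\nabla c_r\|_{L^2}^2+\mathcal R.
\]
Put $f:=\sN-\lambda$. Since $r\sN'=D'/H-\sN-2\nu\sN$, we obtain
\begin{align}
rf'&=2y+\mathcal R,\label{eq:monotone}\\
Q(c_r)&=(2\lambda+1)f+f^2+y+\mathcal R.\label{eq:Qf}
\end{align}

\step{2}{Use of minimality}
Let $w\in H^1(B_1;T_N)$ have trace $c_r$. Then $\int_{B_1}|w|^2\leq C(1+\int_{B_1}|\nabla w|^2)$. Comparing $u$ with $H^{1/2}w(\cdot/r)$ on $B_r$ gives
\[
\sN\leq(1+Cr^2)\int_{B_1}|\nabla w|^2+Cr^2,
\]
where the integral is Euclidean. Hence $\inf_w\int_{B_1}|\nabla w|^2\geq\lambda+f-Cr^2$. By Lemma \ref{lem:epi},
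\[
\kappa^2\sigma(c_r)^2\leq\frac{Q(c_r)}{2\lambda+1}-f+Cr^2.
\]
Together with \eqref{eq:uniformKL} and \eqref{eq:Qf}, this yields
\begin{equation}\label{eq:key}
\omega(|Q(c_r)|)^2\leq C(f^2+y+r^2).
\end{equation}

\step{3}{Integration}
By \eqref{eq:monotone} and \eqref{eq:Qf}, we can fix a large constant $C_1$ such that, with $h:=f+C_1r^2$,
\[
rh'\geq y+r^2\quad\text{and}\quad Q(c_r)\geq(2\lambda+1)f-C_1r^2.
\]
Since $h\to0$ as $r\to0$, the function $h$ is positive. We claim that
\begin{equation}\label{eq:diffineq}
\omega(h/2)^2\leq Crh'.
\end{equation}
If $f\leq C_1r^2$, then $\omega(h/2)^2\leq h/2\leq C_1r^2$, and the claim holds. If $f>C_1r^2$, then $h/2\leq f\leq Q(c_r)$, and \eqref{eq:key} gives $\omega(f)^2\leq C(f^2+y+r^2)$. By \eqref{eq:superlinear}, the term $Cf^2$ can be absorbed into the left side for small $r$. This proves \eqref{eq:diffineq}.

Consequently,
\[
\|\partial_rc_r\|_{L^2}=\frac{\sqrt y}r\leq\frac{h'}{\sqrt{rh'}}\leq\frac{Ch'}{\omega(h/2)},
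\]
and so
\[
\int_0^{r_0}\|\partial_rc_r\|_{L^2}\,dr\leq C\int_0^{h(r_0)/2}\frac{dt}{\omega(t)}<\infty.
\]
Thus $c_r$ has a limit $\varphi$ in $L^2(S^2)$. Every subsequential limit in Theorem \ref{thm:blowup} equals $r^\lambda\varphi$, so the whole family $u_r$ converges to this map.
\end{proof}

\subsection{Application to the thin obstacle problem and optimal partitions}\label{subsec:applications}

\begin{proof}[Proof of Corollary \ref{main:signorini}]
The negative part $w^-$ has zero trace on $\{x_3=0\}$, so
\[
u:=\big(w^+,\ w^-1_{\{x_3>0\}},\ w^-1_{\{x_3<0\}}\big)\in H^1(B_1;T_3).
\]
We check that $u$ minimizes the Dirichlet integral. Let $v\in H^1(B_1;T_3)$ have the same boundary values. On the upper half-ball $B_1^+$, define
\[
w_1(x):=-\beta_2(v(x)),\qquad w_2(x):=-\beta_3(v(x_1,x_2,-x_3)).
\]
Both functions equal $w$ on the upper hemisphere, and $w_1+w_2=2v_1\geq0$ on $\{x_3=0\}$. The even extension of $(w_1+w_2)/2$ is therefore a competitor for $w$. By convexity,
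\[
\int_{B_1}|\nabla v|^2=\int_{B_1^+}\big(|\nabla w_1|^2+|\nabla w_2|^2\big)\geq2\int_{B_1^+}|\nabla w|^2=\int_{B_1}|\nabla u|^2.
\]
Since $w$ is harmonic and not identically zero in $B_1^+$, Hypothesis \ref{hyp} holds at $x_0$. Finally, $|w|=|u|$ and $w=\beta_1(u)$, so Theorems \ref{main:unique} and \ref{main:discrete} give the conclusions. (A homogeneous solution of positive degree has that degree as its frequency at the origin.)
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:partition}]
Set $b_j=\int_\Omega|\nabla u_j|^2$, so that $\sE(u)=0$. By Theorem \ref{thm:regularity}, it suffices to show that $u$ is a local minimizer of $\sE$.

Let $v$ agree with $u$ outside a small ball, and let $u^t$ be the geodesic from $u$ to $v$. Along a unit-speed geodesic of $T_N$, the function $\sum b_jy_j^2$ is $C^1$, with second derivative at most $2\max_jb_j$. If the ball is small enough, then \eqref{eq:pointwise} and the Poincar\'e inequality for $d(u,v)$ give $\sE(u^t)\leq t\sE(v)$.

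Put
\[
q_j(t):=\int\big(|\nabla u_j^t|^2-b_j(u_j^t)^2\big),\qquad m_j(t):=\int(u_j^t)^2=1+O(t).
\]
Lower semicontinuity gives $\liminf_{t\to0}q_j(t)\geq0$. Since $\sum_jq_j(t)\leq t\sE(v)$, each $q_j(t)$ tends to zero. Normalizing the components of $u^t$ and using the minimality of $u$ gives $\sum_jq_j(t)/m_j(t)\geq0$. Therefore
\[
t\sE(v)\geq\sum_jq_j(t)=\sum_j\frac{q_j(t)}{m_j(t)}+o(t)\geq o(t),
\]
and so $\sE(v)\geq0=\sE(u)$.
\end{proof}

\end{document}
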